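\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}
\def\eps{\varepsilon}
\def\E{\mathbb{E}}
\def\bX{\mathbf{X}}
\def\bZ{\mathbf{Z}}
\def\la{\langle}
\def\ra{\rangle}
\title{On the Exponent in the Corners Theorem.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction.}

A \emph{corner} is a triple $\{(x,z),(x+d,z),(x,z+d)\}$ with $d\ne0$. For a positive integer $N$ put
$$L(N)=\frac1{N^2}\max\{|A| : A\subseteq[1,N]^2 \text{ has no corner with } d>0\}.$$
Ajtai and Szemer\'edi \cite{AS} showed that $L(N)\to0$. Behrend's construction \cite{Be} gives $L(N)\gg\exp(-C(\log N)^{1/2})$. The problem of finding a reasonable upper bound was posed by Gowers \cite{Go} and solved by Shkredov \cite{Sh}.

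\begin{theorem}[Shkredov]
$L(N)\ll(\log\log N)^{-1/73}$.
\end{theorem}

For progressions of length three, Kelley and Meka \cite{KM} found a density bound of the shape $\exp(-(\log N)^c)$. By Raghavan's work \cite{Ra} any $c<1/6$ is admissible. A bound of this shape for corners is due to Jaber, Liu, Lovett, Ostuni and Sawhney \cite{J}.

\begin{theorem}[\cite{J}]
Let $G$ be a finite abelian group. A subset of $G\times G$ without corners has density at most $\exp(-c(\log|G|)^{1/600})$. For $G=\mathbf F_2^n$ the exponent $1/600$ can be replaced by $1/178$.
\end{theorem}

We raise these exponents to $1/10-\eps$ and $1/7-\eps$.

\begin{theorem}\label{main}
For every $\eps>0$ there is $C(\eps)$ with the following property. Let $G$ be a finite abelian group, $A\subseteq G\times G$, $|A|\ge\delta|G|^2>0$, and
$$\log|G|\ge C(\eps)\log^{10+\eps}(2/\delta).$$
Then $A$ contains a corner. If $G$ has exponent $q\ge2$, then the condition $\log|G|\ge C(\eps)\log^{7+\eps}(2/\delta)\log q$ is also sufficient.
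\end{theorem}

\begin{cor}\label{cor}
For every $\eps>0$ we have $L(N)\ll_\eps\exp(-(\log N)^{1/10-\eps})$.
\end{cor}

The exponent $1/2$ of Behrend's example is not reached.

Let us describe the argument. As in \cite{J}, we study $A$ inside a container $\{(x,z):x\in X,\ z\in Z,\ x+z\in Y\}$, where $X$ and $Z$ lie in translates of a Bohr set. Corners are the triangles formed by three bipartite graphs. Following \cite{KM,KLM}, we count them by H\"older's inequality and spectral positivity. Write $\ell=\log(2/\delta)$. Our sets $X,Y,Z$ have density about $\exp(-\ell^2)$, so a direct use of H\"older's inequality needs an exponent of size $\ell^2$. This is too expensive.

Instead we use the inequality twice, along each diagonal $x+z=y$ and then across the diagonals, both times with exponent about $\ell$. The second step leads to a question about correlations of a family of functions on $G$. It is answered in \S4, at a cost in dimension which is proportional to the increment obtained. The tools for this are prepared in \S\S2 and 3. In \S5 the container is chosen by maximizing one functional. In \S6 we estimate the numbers of complete bipartite subgraphs in our graphs, and \S7 finishes the proof.

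Sifting and the positivity arguments come from \cite{KM}; see \cite{BS} for Bohr sets. Random sampling of convolutions is due to Croot and Sisask \cite{CS}, and its combination with Chang's lemma to Sanders \cite{Sa}. Sanders' bounds were recently improved by Fei \cite{Fe} and by Hosseini, Kelley and Lovett \cite{HKL}; see also \cite{PRS} for groups of bounded exponent. We take two ideas from \cite{HKL}: sampling errors of several convolution factors multiply, and Chang's lemma should be applied to the square root of a density. The role that torsion plays there is played here by Marchaud's inequality \cite{Ma}. Section 6 is a version of the relative sifting of \cite{J}, which goes back to the densification of Conlon, Fox and Zhao \cite{CFZ}.

\section{On Bohr sets.}

Fix $0<\eta<1/100$. Let $\ell$ be large, and put
$$\lambda=\log\ell,\qquad \theta=\ell^{-1-\eta},\qquad D=2\ell\lambda/\theta,\qquad p=2\lceil D\lambda/2\rceil .$$
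Implied constants may depend on $\eta$ and on other quantities which are called fixed. The symbol $o(1)$ refers to $\ell\to\infty$, uniformly in $G$.

The uniform probability measure on a set $B$ is $\mu_B$, and $nB$ is the $n$-fold sumset. The letters $\Omega,\Xi$ denote finite probability spaces. For functions $F,w$ on $\Omega\times G$ and a probability measure $T$ on $G$ we write
$$\la F,w\ra=\E_\omega\sum_xF(\omega,x)w(\omega,x),\qquad (F*T)(\omega,x)=\sum_uT(u)F(\omega,x+u).$$
The norm of $L^q(V)$ is taken with respect to $\mu_V$.

For a nonempty set of characters $\Gamma$ and $0<\rho\le2$, the Bohr set $B(\Gamma,\rho)$ consists of all $x$ such that $|\gamma(x)-1|\le\rho$ for $\gamma\in\Gamma$. The pair $(\Gamma,\rho)$ is part of the data. We put $\dim B=|\Gamma|$ and $B_t=B(\Gamma,t\rho)$. The set $B$ is \emph{regular} if $\bigl||B_{1+t}|/|B|-1\bigr|\le100|t|\dim B$ whenever the right side is at most $1$. It is known \cite{Bo,TV} that $B_t$ is regular for some $t\in[1/2,1]$, and that
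\begin{equation}\label{size}
|B|\ge(\rho/8)^{\dim B}|G|.
\end{equation}
Apart from dilates written as $B_t$, we use regular Bohr sets only. The local form of Chang's lemma is due to Sanders; see \cite[Proposition 5.3]{SS}.

\begin{lemma}\label{chang}
Let $B=B(\Gamma,\rho)$, $T\subseteq B$, $|T|\ge e^{-P}|B|$, $P\ge1$, and $0<\eps\le1$. There are a set $\Lambda$ of $O(P)$ characters and $\rho'\gg\rho\eps/(|\Gamma|^2P)$ such that $|\gamma(x)-1|\le\eps$ whenever $x\in B(\Gamma\cup\Lambda,\rho')$ and $|\E_{t\in T}\gamma(t)|\ge1/2$.
\end{lemma}

We write $B(\Gamma',\rho')\prec B(\Gamma,\rho)$ if $\Gamma'\supseteq\Gamma$ and $\rho'\le\ell^{-100}\rho$. For each $B$ choose a regular dilate $B^{(1)}=B_t$ with $\ell^{-100}/2\le t\le\ell^{-100}$, and put $B^{(j+1)}=(B^{(j)})^{(1)}$. A \emph{cell} of $B$ is a set $U$ with $x+B\subseteq U\subseteq x+B+B^{(1)}$ for some $x$.

Let $\dim B\le\ell^{50}$ and $W\prec B$. By regularity $|B+nW|=(1+o(1))|B|$ for fixed $n$. Hence, for $H\ge0$ and any probability measure $\tau$ on $2W$,
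\begin{equation}\label{avg}
\E_{x\in B}H(x)\le(1+o(1))\max_y\E_{t\sim\tau}H(y+t).
\end{equation}

For real functions $u,v$ on $\Omega\times G$ define
$$\Phi^B_{u,v}(y)=\frac1{|B|}\E_\omega\sum_xu(\omega,x)v(\omega,y-x),\qquad
\Phi^B_u(t)=\frac1{|B|}\E_\omega\sum_xu(\omega,x)u(\omega,x+t).$$
The superscript is omitted when $B$ is clear. Let $\tau_B$ be the law of the difference of two independent uniform elements of $B^{(2)}$, and let $\|\cdot\|_{B,q}$ be the norm of $L^q(\tau_B)$. A function is \emph{positive definite} if its Fourier coefficients are nonnegative. Both $\Phi_u$ and $\tau_B$ are such.

\begin{lemma}\label{four}
Let $q$ be even.

1) For all $y$ we have $\|\Phi_{u,v}(y+\cdot)\|_{B,q}^2\le\|\Phi_u\|_{B,q}\|\Phi_v\|_{B,q}$.

2) A product of positive definite functions has nonnegative $\tau_B$-mean. In particular, if $\Psi$ and $\Psi'-\Psi$ are real and positive definite, then $\|\Psi\|_{B,q}\le\|\Psi'\|_{B,q}$.
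\end{lemma}

\begin{proof}
If $\Psi_i=\sum_\gamma c_i(\gamma)\gamma$, then the mean of $\prod\Psi_i$ is $\sum\prod c_i(\gamma_i)\cdot\E_{\tau_B}\prod\gamma_i$, and the last factor is nonnegative. This gives 2). The coefficients $c,c_u,c_v$ of $\Phi_{u,v}(y+\cdot),\Phi_u,\Phi_v$ satisfy $|c|^2\le c_uc_v$. So 1) follows from the same formula and the Cauchy--Schwarz inequality.
\end{proof}

\section{On sifting and almost periods.}

In this section $\dim B\le\ell^{50}$ and $B'=B^{(1)}$.

\begin{defn}
A \emph{density} is a function $w\ge0$ on $\Omega\times G$ with $\la1,w\ra=1$. It has \emph{deficit at most $s$ on $B$} if $w(\omega,x)\le e^s1_U(x)/|U+B|$ for some $U\subseteq G$. Probability measures on $G$ correspond to the case of a one-point $\Omega$.
\end{defn}

A bound for the deficit remains true when $B$ is made smaller. It implies that
\begin{equation}\label{test}
\la H,w\ra\le e^s\max_x\E_\omega H(\omega,x)\qquad(H\ge0).
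\end{equation}
A measure on $B'$ which is bounded by $e^P/|B'|$ has deficit at most $P+1$ on $B^{(2)}$. For $u\in G^n$ put $\bar u=u_1+\dots+u_n$.

\begin{lemma}\label{sift}
Let $n$ be fixed. Let $w$ be a density on $\Xi\times G$ of deficit at most $s$ on $B$. Let $\pi$ be a density on $\Omega\times G^n$ with $\pi\le e^P1_V/|V+B^n|$, where $V\subseteq G^n$. Let $F:\Xi\times\Omega\times G\to[0,e^m]$ satisfy
\begin{equation}\label{mean}
\E_\omega\sum_{u\in V+(B')^n}F(\xi,\omega,x+\bar u)\le e^{m_1}|V+B^n|\quad\text{for all }\xi,x
\end{equation}
(one can always take $m_1=m$). Put $h(\xi,x)=\E_\omega\sum_u\pi(\omega,u)F(\xi,\omega,x+\bar u)$. Suppose that $\la h^N,w\ra\ge H^N$ for a positive integer $N$ and some $H\ge1$, and let $\Delta>0$.

Then there are a density $w'$ of deficit at most $Nm+s+2$ on $B_{1/2}$, and a probability measure $T\le e^{N(P+m_1)+s+2}/|B'|^n$ on $(B')^n$, such that for independent $(\xi,y)\sim w'$ and $v\sim T$
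$$\mathbb P\bigl(h(\xi,y+\bar v)\le He^{-\Delta}\bigr)\le4e^{s-N\Delta}.$$
If $U$ is the set in the deficit bound for $w$, then $w'$ is supported on $\Xi\times(U+B_{1/2})$. If $\Omega$ is a point and $\pi$ is a product measure, then $T$ is a product measure.
\end{lemma}

\begin{proof}
Put $U'=U+B_{1/2}$. Since $U-\bar v\subseteq U'$ for $v\in(B')^n$, we have
$$I:=\E_\xi\E_{y\in U'}\E_{v\in(B')^n}h(\xi,y+\bar v)^N\ge e^{-s}H^N|U+B|/|U'|.$$
Expand the power using variables $(\omega_i,u_i)_{i\le N}$, and substitute $z_i=u_i+v$. Write $\chi=(\omega_i,z_i)_{i\le N}$, and integrate over $\chi$ by averaging over the $\omega_i$ and summing over $z_i\in V+(B')^n$. Then $I=\int a_\chi b_\chi$, where
$$a_\chi=\E_\xi\E_{y\in U'}\prod_iF(\xi,\omega_i,y+\bar z_i),\qquad b_\chi=\E_{v\in(B')^n}\prod_i\pi(\omega_i,z_i-v).$$
Here $\int b_\chi=1$ and $\int a_\chi\le J:=(e^{m_1}|V+B^n|)^N$.

Choose $\chi$ with law $a_\chi b_\chi/I$. Let $w'$ and $T$ be proportional to the two displayed products, on $\Xi\times U'$ and on $(B')^n$ respectively. The probability in the statement has expectation at most $(He^{-\Delta})^N/I\le e^{s-N\Delta}$. Each of the events $a_\chi<I/4$ and $b_\chi<I/(4J)$ has probability at most $1/4$. By Markov's inequality some $\chi$ avoids both and satisfies the required estimate. For this $\chi$ we have $w'\le4e^{Nm+s}/|U+B|$ and $T\le4e^{N(P+m_1)+s}/|B'|^n$. Finally, $U'+B_{1/2}\subseteq U+B$.
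\end{proof}

\begin{lemma}\label{period}
Fix $0<\zeta,\eps<1/10$ and put $n=2\lceil1/\zeta\rceil$. Let $1\le s,P\le\ell^{20}$. Let $w$ have deficit at most $s$ on $B_{1/2}$, and let $T_1,\dots,T_n\le e^P/|B'|$ be probability measures on $B'$. Suppose that $g:\Omega\times G\to[0,1]$ and $\la g*T_1*\dots*T_n,w\ra\ge1-\eps$. Then there are $W\prec B$ and a density $w'$ of deficit $O(s)$ on $B_{1/4}$ such that
$$\la g*T_1*\dots*T_n*\mu_W,w'\ra\ge1-3\eps,\qquad\dim W\le\dim B+O(s^{1+2\zeta}P\lambda).$$
The radius of $W$ is at least $\ell^{-O(1)}$ times that of $B$.
\end{lemma}

\begin{proof}
In this proof $\|u\|_r^r=\la|u|^r,1\ra$. Let $U$ be the set in the deficit bound for $w$, and $V=|U+B_{1/2}|$. We may assume that $g$ vanishes outside $U+nB'$. Then $g$ and $h=g*T_1*\dots*T_n$ are supported on $\Omega\times(U+B_{1/4})$. For an even $r=O(s)$, which we take large enough,
$$\|h\|_r^r\ge e^{-s}(1-\eps)^rV\ge(1-2\eps)^rV.$$
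Thus $w'=h^r/\|h\|_r^r$ has deficit $O(s)$ on $B_{1/4}$, and $\la h,w'\ra\ge1-2\eps$ by H\"older's inequality. Put $\Delta_tu(x)=u(x+t)-u(x)$. It is enough to find $W$ such that $\|\Delta_tw'\|_1\le\eps$ for $t\in W$.

Let $M,b$ be integers, to be chosen with $b=O(\log r)$. For $1\le i\le n$ and $0\le j<nb$ take an independent sample $a_{ij}$ of $M$ points with law $T_i$. Let $E_{ij}$ be the operator of convolution with the empirical measure of $a_{ij}$ minus $T_i$. These operators commute and have norm at most $2$. The Marcinkiewicz--Zygmund inequality gives $\E\|E_{ij}u\|_r^r\le\kappa^r\|u\|_r^r$, where $\kappa=O(\sqrt{r/M})$. So, with probability at least $1-2^nnb2^{-r}\ge1/2$,
\begin{equation}\label{good}
\Bigl\|\prod_{i\in I}E_{ij}\,g\Bigr\|_r\le2\kappa^{n/2}V^{1/r}\quad\text{for all $j$ and all }I\subseteq[1,n],\ |I|=n/2 .
\end{equation}
Call such arrays $a=(a_{ij})$ good. There are at least $\frac12(e^{-P}|B'|)^{n^2bM}$ of them.

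Let $a\oplus t$ be obtained by adding $2^jt$ to each point of each $a_{ij}$. Take a regular dilate $B^*$ of $B'$, smaller by a factor $2^{nb}\ell^{O(1)}$, such that $|B'+2^{nb}B^*|\le2|B'|$. The arrays $a\oplus(-t)$ with $a$ good and $t\in B^*$ take at most $(2|B'|)^{n^2bM}$ values. Hence for some $a_0$ the set $T=\{t\in B^*:a_0\oplus t\text{ is good}\}$ has density $e^{-O(bMP)}$ in $B^*$.

Let $t\in T-T$. There are good arrays $a$ and $a\oplus t$, with operators $E_{ij}$ and $E'_{ij}$. If $S$ is the shift by $2^jt$, then $(S-1)(u*T_i)=(E'_{ij}-SE_{ij})u$. Therefore
$$\Delta_{2^jt}^nh=\prod_{i=1}^n(E'_{ij}-SE_{ij})g.$$
Each term of the expanded product contains $n/2$ operators from one of the two arrays. By (\ref{good}) we get $\|\Delta^n_{2^jt}h\|_r\ll\kappa^{n/2}V^{1/r}$ for $j<nb$.

Now we use Marchaud's argument. For $1\le i<n$ and any $x$, the identity $\Delta_{2x}^i=\Delta_x^i(2+\Delta_x)^i$ gives $\|\Delta_x^ih\|_r\le\frac12\|\Delta_{2x}^ih\|_r+O(\|\Delta_x^{i+1}h\|_r)$. After $b$ iterations,
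$$\|\Delta_x^ih\|_r\ll2^{-b}V^{1/r}+\max_{j<b}\|\Delta_{2^jx}^{i+1}h\|_r .$$
Using this for $i=1,\dots,n-1$, we obtain $\|\Delta_th\|_r\ll(2^{-b}+\kappa^{n/2})\|h\|_r$. Choose $b=O(\log r)$ and $M=O(r^{1+2\zeta})$ so that $\|\Delta_th\|_r\le\eps\|h\|_r/(10r)$. By H\"older's inequality the function $\phi=\sqrt{w'}$ then satisfies $\|\Delta_t\phi\|_2\le r\|\Delta_th\|_r/\|h\|_r\le\eps/10$.

By Parseval's identity $\|\Delta_x\phi\|_2^2=\sum_\gamma c(\gamma)|\gamma(x)-1|^2$, where $c\ge0$ and $\sum c=1$. Averaging over $x=t_1-t_2$ with $t_1,t_2\in T$, we see that the characters with $|\E_T\gamma|<1/2$ have total weight at most $\eps^2/150$. Apply Lemma \ref{chang} to $T\subseteq B^*$ with $\eps/10$, and let $W\prec B$ be a regular dilate inside the resulting Bohr set. For $x\in W$ we get $\|\Delta_x\phi\|_2\le\eps/2$, and so $\|\Delta_xw'\|_1\le\eps$.
\end{proof}

\section{On moments of correlations.}

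\begin{theorem}\label{moment}
For fixed $0<\eps\le1$ there is an integer $Q=Q(\eps,\eta)\ge2$ such that the following holds for large $\ell$. Let $\dim B\le\ell^{30}$, $F:\Omega\times G\to[0,e^{m_0}]$, $1\le m_0\le\ell^4$, and $M_0\ge\eps$. Let $q$ be a positive integer with $P:=qm_0\le\ell^5$. Suppose that
\begin{equation}\label{hyp}
\max_x\bigl(\E_\omega(F*\mu_W)(\omega,x)^Q\bigr)^{1/Q}\le\exp\Bigl(M_0+\frac{\dim W-\dim B}{P\ell^\eta}\Bigr)
\end{equation}
for all $W\prec B$ such that $\dim W\le\dim B+\ell^{10}$ and the radius of $W$ is at least $e^{-\lambda^3}$ times that of $B$. Then $\|\Phi_{F1_U}\|_{B,q}\le e^{12M_0}$ for every cell $U$ of $B$.
\end{theorem}

\begin{proof}
Assume the contrary. Put $\zeta=\eta/14$, $n=2\lceil1/\zeta\rceil$ and $\delta=\zeta/(40(n+5))$. A \emph{position} consists of a function $F'$, a probability measure $R$ on $G$, a density $w$ on $\Omega\times G$, and numbers $m,M,P',b$ such that
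$$0\le F'\le\min(e^m,F*\varrho),\qquad\la F'*R,w\ra\ge e^M,\qquad M\ge3M_0,\quad m\le m_0,\quad P'\ge P.$$
Here $\varrho$ is some probability measure, and the deficits of $R$ and $w$ on some $B^{(j)}$ are at most $P'$ and $bM$. Note that $M\le m\le P'$, and that a bounded quantity is $O(M)$. We shall construct an infinite sequence of positions and then show that it cannot exist.

\emph{The first position.} Let $N=\max(q,C)$ with $C$ a large constant. For some $t_0\in B^{(2)}$, the mean of $\Phi_{F1_U}^N$ on $t_0+B^{(2)}$ exceeds $e^{12M_0N}$. The number $a=\la F,1_U\ra/|B|$ lies in $[e^{-m_0},2e^{m_0}]$. Apply Lemma \ref{sift} on $B^{(3)}$, with one convolution factor and with $\Xi$ a point, to the function $aF1_U$, the density $\pi=F1_U/(a|B|)$ and the uniform measure on $t_0+B^{(2)}$. Take $\Delta=\eps/2$. We obtain measures $R_1,R_2$ on $3B^{(2)}$ of deficit $O(P)$ with
$$\E_{x_1\sim R_1,\,x_2\sim R_2}\Phi_{F1_U}(x_1+x_2)\ge e^{11M_0}.$$
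Put $U^+=U+3B^{(2)}$. By the Cauchy--Schwarz inequality, either $R_1$ or the reflection of $R_2$ is a measure $R$ with $\E_\omega\E_{x\in U^+}(F*R)^2>e^{10M_0}$. The values of $F*R$ above $e^{4M_0}$ contribute at least $2\eps$ to this mean. So for some $M\ge4M_0$ the set $\{F*R>e^M\}$ has relative measure at least $\eps e^{-3M-3}$ in $\Omega\times U^+$. Let $w$ be constant on this set and zero elsewhere. We have a position with $F'=F$, $m=m_0$, $P'=O(P)$ and $b=b_0$, where $b_0\ge4$ is a constant.

\emph{The step.} Constants in this part may depend on $b$. Apply Lemma \ref{sift} with one convolution factor and $\Xi$ a point, with $\pi=w$, and with $R$ in the role of $w$. Take $\Delta=\delta M/2$ and $N=\lceil(P'+C)/\Delta\rceil$. By (\ref{hyp}) for $W=B^{(j+1)}$, condition (\ref{mean}) holds with $m_1=M_0$. We obtain a measure $T_0$ of deficit $O(P'm/M)$, and a measure $R'$ on $B^{(j+1)}$ of deficit $O(P')$, such that $\la F'*T_0*R',w\ra\ge e^{(1-\delta)M}$.

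Repeat this with $F'*T_0$ and $R'$ on a smaller set $B^{(i)}$, and so on, $n$ more times. We arrive at
$$\la\psi*T_1*\dots*T_n,w\ra\ge e^{(1-(n+1)\delta)M},\qquad\psi=F'*T_0*R''.$$
Here $R''$ has deficit at most $C_1P'$, where $C_1=C_1(b)$, and $T_1,\dots,T_n$ are measures on $2B^{(j+1)}$ of deficit $O(P'm/M)$. The left side equals $\la\psi,w^+\ra$, where $w^+$ is an average of small translates of $w$ and has deficit at most $bM$ on $B^{(j+1)}$. Let $K=K(b)\ge\max(2,b,C_1^{1/\zeta})$ be large, and put $\psi_0=\min(\psi,e^{KM})$.

\emph{Case 1: $\la\psi_0,w^+\ra<e^{(1-(n+2)\delta)M}$.} Then $\la\psi-\psi_0,w^+\ra\gg1$. As $K$ is large, for some $M'\ge KM$ the set $\{\psi>e^{M'}\}$ has $w^+$-measure at least $e^{-3M'}$. Condition $w^+$ on this set. Together with $F'*T_0$ and $R''$, this gives a position with parameters $m,M',C_1P',b_0$.

\emph{Case 2: the opposite inequality holds.} Apply Lemma \ref{sift} to $h=\psi_0*T_1*\dots*T_n$, with $\Xi=\Omega$, $\pi=T_1\times\dots\times T_n$, $\Delta=\delta M$ and a large $N=O(1)$. It gives a density of deficit $O(M)$ and $n$ measures of deficit $O(P'm/M)$. Apply Lemma \ref{period} to them, with a small fixed error and with $g$ the indicator of $\{h>e^{(1-(n+3)\delta)M}\}$. We get a Bohr set $W$, a probability measure $\varrho'$, and a density $w'$ of deficit at most $b'M$, $b'=b'(b)$, such that $F''=F'*\varrho'*\mu_W$ satisfies
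\begin{equation}\label{step}
\la F''*R'',w'\ra\ge e^{(1-(n+4)\delta)M},\qquad\dim W-\dim B\ll M^{2\zeta}P'm\lambda .
\end{equation}
We check below that $b=O(1)$ and $P'\ll Pm_0^\zeta$. Thus $\dim W-\dim B\le Pm\ell^{13\zeta}$. By (\ref{hyp}) and Minkowski's inequality,
$$\max_x(\E_\omega F''(\omega,x)^Q)^{1/Q}\le e^{M_1},\qquad M_1=M_0+m\ell^{-\zeta}.$$
Let $Q\ge4b'$. By H\"older's inequality and (\ref{test}), the inner product in (\ref{step}) is at most $e^{M/4+M_1}$. Hence $M_1\ge M/2$. Since $M_0\le M/3$, it follows that $M\le6m\ell^{-\zeta}$.

Replace $F''$ by $\min(F'',e^{m'})$, where $m'=b'M+2M_1+C$. By (\ref{test}) the inner product drops by at most $e^{b'M+2M_1-m'}=e^{-C}$. So we have a position with parameters $m'$, $(1-(n+5)\delta)M$, $C_1P'$, $b'$, and here $m'\le m\ell^{-\zeta/2}$.

\emph{Termination.} Since $\eps\le m\le\ell^4$, Case 2 can occur fewer than $10/\zeta$ times. Until this limit is reached, $b$ stays in a finite list of constants which does not depend on $Q$; this determines $Q$. Also $M$ loses in total a factor of at most $4/3$, so that $M\ge3M_0$ is preserved. In Case 1 the number $M\le m_0$ at least doubles, and $P'$ is multiplied by at most $(M'/M)^\zeta$. Therefore $P'\ll Pm_0^\zeta$ throughout, and there are $O(\lambda)$ steps. All radii used are at least $e^{-O(\lambda^2)}$ times that of $B$, so the applications of (\ref{hyp}) were legitimate. But every position has a successor. This is a contradiction.
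\end{proof}

\section{On dense subsets of Bohr sets.}

Define the \emph{cost} of $B=B(\Gamma,\rho)$ by
$$c(B)=\frac{\dim B}{\ell^{5+5\eta}}+\frac{\lceil\log(2/\rho)\rceil}{\ell^{1+2\eta}},$$
and put $\kappa_0=2\lambda^2/\theta$. Dividing the radius by at most $e^{\lambda^3}$ changes $\kappa_0c$ by $o(1)$. Also $3p^2\lambda\ell^\eta\kappa_0\le\ell^{5+5\eta}$. So Theorem \ref{moment}, with $\Omega$ a point and $M_0$ an arbitrarily small constant, gives the following.

\begin{lemma}\label{flat}
Let $\dim B\le\ell^{30}$ and $F:G\to[0,e^{3p}]$. Suppose that $F*\mu_W\le e^{o(1)+\kappa_0(c(W)-c(B))}$ for all $W\prec B$. Then $\|\Phi_{F1_U}\|_{B,q}\le1+o(1)$ for all cells $U$ of $B$ and all positive integers $q\le p\lambda$.
\end{lemma}

\begin{defn}
A set of density $\delta$ in a translate of $B$ is \emph{$\kappa$-spread} there if its density in every translate of every $W\prec B$ is at most $\delta e^{\kappa(c(W)-c(B))}$.
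\end{defn}

\begin{lemma}\label{extract}
Let $\dim B\le\ell^{30}$, $1\le\kappa\le\kappa_0$, and let $E$ lie in a translate of $B$. Then $E$ has a partition $E_1,E_2,\dots$, where $E_i$ is a $\kappa$-spread subset of density $\delta_i$ of a translate of some $W_i\prec B$, and
$$\delta_ie^{-\kappa(c(W_i)-c(B))}\ge t_i/2,\qquad t_i=|E_i\cup E_{i+1}\cup\cdots|/|B|.$$
\end{lemma}

\begin{proof}
Choose $W_1\prec B$ and $x$ to maximize $e^{-\kappa c(W_1)}|E\cap(x+W_1)|/|W_1|$. The maximum exists because only finitely many costs lie below any bound. The set $E_1=E\cap(x+W_1)$ is spread. The inequality follows by comparison with the best translate of $B^{(1)}$, using (\ref{avg}). Remove $E_1$ and repeat.
\end{proof}

The next proposition chooses the container.

\begin{prop}\label{cont}
Let $A\subseteq G^2$ and $|A|\ge2e^{-\ell}|G|^2$. There are a Bohr set $B$, sets $X,Z$ of densities $\delta_X,\delta_Z$ in translates of $B$, a set $Y$, and numbers $\alpha\ge e^{-\ell}$, $\delta_Y\ge e^{-D/2}$, such that $\delta_X\delta_Ze^{-c(B)}\ge e^{-D}$ and the following holds. Put $\sigma(W)=\lambda^2(c(W)-c(B))$ and
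$$\bX=1_X/\delta_X,\quad\bZ=1_Z/\delta_Z,\quad S(x,z)=\bX(x)\bZ(z)1_Y(x+z)/\delta_Y,\quad H=1_AS/\alpha .$$

1) For $W\prec B$ we have $\bX*\mu_W,\ \bZ*\mu_W\le e^{o(1)+\sigma(W)}$.

2) Let $W\prec B$, and let $\chi(x,z)=1_{X'}(x)1_{Z'}(z)1_{Y'}(x+z)$ for any sets $X',Z',Y'$. On every translate of $W\times W$ the means satisfy $\E H\chi\le e^{o(1)+\sigma(W)}(\E S\chi)^{1-\theta}$.

3) Let $\Pi=\{(x,z)\in B^{(1)}\times B^{(1)}:x+z\in B^{(2)}\}$. For some $x_0,z_0$, the means of $\bX$ on $x_0+B^{(1)}$, of $\bZ$ on $z_0+B^{(1)}$, and of $S$ and $H$ on $(x_0,z_0)+\Pi$ are all $1+o(1)$.
\end{prop}

\begin{proof}
Consider quadruples $(B,X,Z,Y)$ with $X,Z$ nonempty subsets of translates of $B$. Put $\beta=|X||Z|/|B|^2$. For uniform $(x,z)\in X\times Z$, let $P_Y$ be the probability that $x+z\in Y$, and $P_A$ the probability that also $(x,z)\in A$. Maximize
\begin{equation}\label{pot}
P_AP_Y^{\theta-1}\bigl(\beta e^{-c(B)}\bigr)^{\theta/\lambda},
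\end{equation}
which is taken to be $0$ when $P_Y=0$. Mark the data of a maximizer with a star, keep its set $Y$, and put $\alpha=P_A^*/P_Y^*$, $\delta_Y=P_Y^*$. The quadruple $(G,G,G,G)$ shows that the maximum is at least $e^{-\ell}$. Hence $\alpha\ge e^{-\ell}$, $\delta_Y\ge e^{-\ell/\theta}$ and $\beta^*e^{-c(B^*)}\ge e^{-D/2}$.

We refine $X^*,Z^*$ at random by two operations. Let $E$ have density $\delta$ in a translate of a Bohr set $B_0$. Denote the density of the new set by $\delta'$.

\emph{Extraction with parameter $\kappa$.} In Lemma \ref{extract} merge the pieces with $t_i<\delta/\lambda$ into a remainder, whose Bohr set is still $B_0$. Choose a piece with probability proportional to its size. Let $\Delta$ be $\log(\delta'/\delta)$ minus $\kappa$ times the increase in cost. Then $\E e^{-\Delta}\le2\lambda+1$, and the remainder is chosen with probability at most $1/\lambda$.

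\emph{Cutting by $W\prec B_0$.} Choose $E\cap(x+W)$ with probability proportional to its size, and put $\Delta=\log(\delta'/\delta)$. Then $\E e^{-\Delta}\le|B_0+W|/|B_0|=1+o(1)$.

We perform six steps, with corresponding quantities $\Delta_1,\dots,\Delta_6$. First extract from the $x$-set with $\kappa=1$. Second, cut the $z$-set by the new Bohr set. Third, extract from the $z$-set with $\kappa=\lambda^2$; call the new Bohr set $B$, and the increase in cost $c_3$. Fourth, cut the $x$-set by $B$. Call the sets now obtained $X$ and $Z$. Lastly, cut both by $B^{(3)}$. We stop early if a remainder is chosen, or if the second step gives a density below $e^{-D}$. Quantities belonging to omitted steps are $0$. An early stop has probability $o(1)$, and all dimensions are at most $\ell^8$.

The uniform measure on the final product set has expectation $\mu_{X^*\times Z^*}$. For the final quadruple put $a=P_A/P_A^*$ and $y=P_Y/P_Y^*$, so that $\E a=\E y=1$. Let $\Delta$ be the total increase of $\log\beta-c$. Then
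$$\Delta=\Delta_1+\dots+\Delta_6+(\lambda^2-1)c_3-o(1),$$
so $\E e^{-\Delta}\ll\lambda^2$. Thus $v=e^{-\Delta/\lambda}$ satisfies $\E v^2\le1+o(1)$. By maximality and the inequality of the means,
$$a\le y^{1-\theta}v^\theta\le(1-2\theta)y+2\theta\sqrt{yv}=(1-\theta)y+\theta v-\theta(\sqrt y-\sqrt v)^2 .$$
Taking expectations gives $\E(\sqrt y-\sqrt v)^2\le\E v-1$. It follows in turn that $v$, $y$ and $a$ tend to $1$ in $L^1$.

With probability $1-o(1)$ we have $\Delta\le\lambda$ and all $\Delta_i\ge-2\log\lambda$. In that case $c_3\ll1/\lambda$. Whenever $c_3\ll1/\lambda$, the spreadness obtained in the first step gives $\Delta_4\le o(1)$. As the conditional mean of $e^{-\Delta_4}$ is at most $1+o(1)$, we get $\Delta_4=o(1)$ with probability $1-o(1)$.

Fix an outcome of the first four steps, without an early stop, for which $\Delta_1,\dots,\Delta_4\ge-2\log\lambda$, both $c_3$ and $\Delta_4$ are $o(1)$, and the conditional means of $|a-1|$ and $|y-1|$ are $o(1)$. Property 1) follows from the spreadness obtained in the first and third steps. Moreover,
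$$\delta_X\delta_Ze^{-c(B)}\ge\lambda^{-8}\beta^*e^{-c(B^*)}\ge e^{-D}.$$

For 2), intersect $X\cap X'$ and $Z\cap Z'$ with the given translates of $W$, and let $\beta'$ be the product of their densities. Compare these sets and $Y\cap Y'$ with the maximizer of (\ref{pot}). This gives
$$\E H\chi\le(\E S\chi)^{1-\theta}\Bigl(\frac{\beta'}{\delta_X\delta_Z}\Bigr)^{\theta-\theta/\lambda}\bigl(\lambda^8e^{c(W)-c(B)}\bigr)^{\theta/\lambda}.$$
By 1) we have $\beta'\le\delta_X\delta_Ze^{o(1)+2\sigma(W)}$, and 2) follows.

For 3), put $\bX'=\bX*\mu_{B^{(3)}}$ and $\bZ'=\bZ*\mu_{B^{(3)}}$. By 1), each is within $o(|B|)$, in the sum norm, of the indicator of its translate of $B$. The last two steps select the square $(x,z)+B^{(3)}\times B^{(3)}$ with probability $\bX'(x)\bZ'(z)/|B|^2$. The means of $H$ and $S$ on this square are $a\bX'(x)\bZ'(z)$ and $y\bX'(x)\bZ'(z)$. Hence these means, as functions of $(x,z)$, are within $o(|B|^2)$ of the indicator of the translate of $B\times B$.

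The measure $\mu_\Pi$ changes by $o(1)$ in total variation under shifts from $B^{(3)}\times B^{(3)}$, and so does $\mu_{B\times B}$ under shifts from $\Pi$. So the same approximation holds for the means of $H$ and $S$ on $(x,z)+\Pi$. By 1), the functions $\bX*\mu_{B^{(1)}}$ and $\bZ*\mu_{B^{(1)}}$ are also $1+o(1)$ on almost all of their translates of $B$. Thus almost every $(x_0,z_0)$ in the translate of $B\times B$ satisfies 3).
\end{proof}

We keep this notation until the end of the paper. Put $y_0=x_0+z_0$ and $Y_0=Y\cap(y_0+B^{(2)})$.

\begin{lemma}\label{Y}
We have $|Y_0|=(1+o(1))\delta_Y|B^{(2)}|$.
\end{lemma}

\begin{proof}
Correlations are taken with respect to $B^{(1)}$. Let $u$ be the restriction of $\bX$ to $x_0+B^{(1)}$, and $u_0=u-1_{x_0+B^{(1)}}$. Define $v,v_0$ in the same way from $\bZ$. By 1) and regularity, the part of $x_0+B^{(1)}$ which can be moved outside by an element of $B^{(2)}$ carries $u$-mass $o(|B^{(1)}|)$. The same is true for $v$. With 3), this gives $\Phi_u=1+\Phi_{u_0}+o(1)$ on $B^{(2)}$, and $\Phi_{u,v}=1+\Phi_{u_0,v_0}+o(1)$ on $y_0+B^{(2)}$.

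For each fixed positive integer $C$, Lemmas \ref{flat} and \ref{four} give
$$(1+o(1))^{Cp}\ge\|1+\Phi_{u_0}\|_{B^{(1)},Cp}^{Cp}\ge\binom{Cp}p\|\Phi_{u_0}\|_{B^{(1)},p}^p\ge C^p\|\Phi_{u_0}\|_{B^{(1)},p}^p .$$
Thus $\|\Phi_{u_0}\|_{B^{(1)},p}=o(1)$, and likewise for $v_0$. By Lemma \ref{four} and (\ref{avg}), $\Phi_{u,v}-1$ has norm $o(1)$ in $L^p(y_0+B^{(2)})$. Put $t=|Y_0|/(\delta_Y|B^{(2)}|)$. The statement about $S$ in 3) and H\"older's inequality now give $1+o(1)=t+o(t^{1-1/p})$.
\end{proof}

\begin{lemma}\label{reg}
Let $W\prec B$ and $\dim W\le\ell^{20}$. Let $V$ be a translate of $W$, or of a Bohr set $W'$ with $W\prec W'$. Let $a:G\to[0,1]$ be supported on a translate of $W$, and let $J$ be either $\bX$ or the constant $1$. Put
$$t=\frac1{|W|}\sum_xa(x)J(x),\qquad\Psi(y)=\frac1{|W|}\sum_xa(x)J(x)\bZ(y-x).$$
Then $\|\Psi\|_{L^p(V)}\le e^{o(1)+2\sigma(W)}t^{1-\theta}+e^{-p}$. The same holds with $\bX$ and $\bZ$ interchanged.
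\end{lemma}

\begin{proof}
Write $a$ as an average of indicators. By concavity we may assume that $aJ=1_E/\delta$, where either $\delta=\delta_X$ and $E\subseteq X$, or $\delta=1$. Apply Lemma \ref{extract} in $W$ with $\kappa=\kappa_0$. The pieces with $t_i<e^{-2p}$ contribute at most $e^{2D-2p}\le e^{-p}$. For the other pieces $\delta_i\ge e^{-3p}$ and $\dim W_i\le\ell^{30}$.

Fix such an $i$ and a point $y_1$. For $y\in y_1+2W_i^{(2)}$ we have $\E_{x\in E_i}\bZ(y-x)=\Phi^{W_i}_{u,v}(y)$, where $u=1_{E_i}/\delta_i$ and $v$ is the restriction of $\bZ$ to a cell of $W_i$. Lemma \ref{flat} applies on $W_i$ to $u$ and to $e^{-\sigma(W_i)}\bZ$. By Lemma \ref{four} and (\ref{avg}),
$$\bigl\|\E_{x\in E_i}\bZ(\cdot-x)\bigr\|_{L^p(V)}\le e^{o(1)+\sigma(W_i)}.$$
Put $s_i=\sigma(W_i)-\sigma(W)$. Lemma \ref{extract} and property 1) give $e^{2s_i/\theta}t_i/2\le\delta_i\le\delta e^{o(1)+\sigma(W)+s_i}$. So $s_i\le\theta(\sigma(W)+1+\log(\delta/t_i))$. It remains to sum over $i$, using
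$$\sum_i\frac{t_i-t_{i+1}}\delta\Bigl(\frac\delta{t_i}\Bigr)^\theta\le\int_0^tx^{-\theta}dx=\frac{t^{1-\theta}}{1-\theta}.\qedhere$$
\end{proof}

\section{On complete bipartite subgraphs.}

Let $\nu=\mu_{Y_0}$. For $y\in Y_0$ put
$$f(x,y)=1_A(x,y-x)\bZ(y-x)/\alpha,\qquad g(z,y)=1_A(y-z,z)\bX(y-z)/\alpha .$$
Both functions are at most $e^{2D}$. All statements about $f$ below have symmetric versions for $g$.

Let $W\prec B^{(2)}$, $\dim W\le\ell^{20}$, and $x_*\in G$. Let $\mu$ be the measure $e^{-\gamma_0}\bX\mu_{x_*+W}$, where $\gamma_0=o(1)+\sigma(W)\ge0$ is chosen, by 1), so that $\mu(G)\le1$. Put $\ell_1=\ell\lambda^2$.

\begin{lemma}\label{three}
Let $Q$ be fixed. For some nonnegative $\gamma=o(1)+3\sigma(W)$ we have
\begin{align}
\int_{X'\times Y'}f\,d\mu\,d\nu&\le e^\gamma\bigl((\mu(X')\nu(Y'))^{1-2\theta}+e^{-D}\bigr),\label{T1}\\
\Bigl\|\int a(x)f(x,\cdot)\,d\mu\Bigr\|_{L^p(\nu)}&\le e^{\gamma+\ell_1}(\mu(a)+e^{-D}),\label{T2}\\
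\Bigl\|\int f(\cdot,y)b(y)\,d\nu\Bigr\|_{L^p(\mu)}&\le e^{\gamma+\ell_1}\label{T3}
\end{align}
for all sets $X',Y'$, all $0\le a\le1$, and all $0\le b\le e^{2QD}$ with $\nu(b)\le1$.
\end{lemma}

\begin{proof}
The measures $\mu$ and $\nu$ have densities at most $e^D$ with respect to the uniform measures on $x_*+W$ and $y_0+B^{(2)}$. In $L^p$ this costs a factor $e^{D/p}=1+o(1)$.

For (\ref{T1}), take $Y'\subseteq Y_0$ and $Z'=G$ in property 2). Average over the squares $(x_*,z)+W\times W$ with $z\in y_0-x_*+B^{(2)}+2W$. By concavity and Lemma \ref{Y},
$$e^{\gamma_0}\int_{X'\times Y'}f\,d\mu\,d\nu\le e^{o(1)+\sigma(W)}\Bigl(e^{\gamma_0}\int_{X'\times Y'}\bZ(y-x)\,d\mu\,d\nu\Bigr)^{1-\theta}.$$
Estimate the last integral by H\"older's inequality in $y$ and Lemma \ref{reg}.

Inequality (\ref{T2}) follows from Lemma \ref{reg}, because $f(x,y)\le e^\ell\bZ(y-x)$, $t^{1-\theta}\le e^{2\theta D}t+e^{-D}$ and $\theta D=2\ell\lambda$.

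For (\ref{T3}), the density of $b\,d\nu$ on $y_0+B^{(2)}$ is at most $K=e^{(2Q+1)D}$. Divide it by $K$, and write it as an average of its restrictions to translates of $W$. Apply Lemma \ref{reg} with $J=1$ to their reflections. By concavity, the left side of (\ref{T3}) is at most $e^{\ell+o(1)+2\sigma(W)}(K^\theta+Ke^{-p})$.
\end{proof}

\begin{prop}\label{grid}
Fix $\eps>0$ and $Q$, and let $k\ge\ell$ be an integer with $k=O(\ell)$. On $Y_0^k\times G$ define $F(y_1,\dots,y_k,x)=\bX(x)\prod_if(x,y_i)$. Then
$$\bigl(\E_{\omega\in Y_0^k}(F*\mu_W)(\omega,x_*)^Q\bigr)^{1/Q}\le e^{k(2\eps+7\sigma(W))}.$$
\end{prop}

\begin{proof}
Put $\Theta_0=1$, $\Theta_j(x_1,\dots,x_j)=\int\prod_{i\le j}f(x_i,y)\,d\nu$, and $r_j=\Theta_j/\max(\Theta_{j-1},1)$. The $Q$th power of the left side equals $e^{Q\gamma_0}\int\Theta_Q^k\,d\mu^Q$, and $\Theta_Q\le\prod_j\max(r_j,1)$. We shall prove that
\begin{equation}\label{tail}
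\mu^j(r_j\ge e^{2\gamma+v})\le2e^{-s},\qquad s=2Qkv,
\end{equation}
for $j\le Q$ and $v\ge\eps$. This implies $\int\max(r_j,1)^{Qk}\,d\mu^j\le3e^{Qk(2\gamma+\eps)}$, and H\"older's inequality then gives the proposition.

By (\ref{T3}) we have $\|r_j\|_p\le e^{\gamma+\ell_1}$. This proves (\ref{tail}) if $\gamma\ge\ell_1$ or $v\ge2\ell_1$. In the remaining case put $m=\lceil6Q\ell_1/v\rceil$. Then
\begin{equation}\label{small}
m\theta=o(1),\qquad\theta s=o(v),\qquad m(s+\ell_1)=o(D).
\end{equation}
Suppose that (\ref{tail}) fails. Write $\xi=(x_1,\dots,x_{j-1})$ and $E_\xi=\{x:r_j(\xi,x)\ge e^{2\gamma+v}\}$. The set $\Xi=\{\xi:\mu(E_\xi)\ge e^{-s}\}$ has measure $t\ge e^{-s}$. For $\xi\in\Xi$ and $0\le i<j$ define
$$u_\xi(y)=\frac1{\mu(E_\xi)}\int_{E_\xi}f(x,y)\,d\mu,\qquad
I_i=\int_\Xi\int u_\xi(y)^m\prod_{h\le i}f(x_h,y)\,d\nu\,d\mu^{j-1}.$$
The measure $\prod_{h<j}f(x_h,y)\,d\nu/\max(\Theta_{j-1},1)$ has mass at most $1$, and the integral of $u_\xi$ against it is at least $e^{2\gamma+v}$. Hence
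\begin{equation}\label{low}
I_{j-1}\ge te^{m(2\gamma+v)}.
\end{equation}

Next we bound $I_0$. Apply (\ref{T1}) to $E_\xi$ and to a level set of $u_\xi$. In view of (\ref{small}), for $v'\ge v/4$ we get
$$\nu(u_\xi>e^{\gamma+v'})\le\max(e^{-v'/(4\theta)},e^{-D/2}).$$
Use this for $v'\le2\ell_1$. For larger $v'$ use the bound $\|u_\xi\|_p\le2e^{\gamma+\ell_1}$, which follows from (\ref{T2}). By (\ref{small}) we obtain $\|u_\xi\|_m\le e^{\gamma+v/3}$, and so
\begin{equation}\label{up}
I_0\le te^{m(\gamma+v/3)}.
\end{equation}

It remains to compare $I_i$ with $I_{i-1}$. Expand $u_\xi^m$ using variables $x'_1,\dots,x'_m$, and fix all variables except $x_i$ and $y$. The integrand of $I_i$ becomes $a(x_i)f(x_i,y)b(y)$, where
$$a=1_\Xi(\xi)\prod_{h\le m}\frac{1_{E_\xi}(x'_h)}{\mu(E_\xi)}\le e^{sm},\qquad
b=\prod_{h<i}f(x_h,y)\prod_{h\le m}f(x'_h,y)\le e^{2(m+Q)D}.$$
Since $D/p=o(1)$, we have $\|b\|_{p/(p-1)}\le\|b\|_\infty^{1/p}\nu(b)^{1-1/p}\le e^{o(m)}(\nu(b)+e^{-D})$. So (\ref{T2}) gives
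$$\int afb\,d\mu\,d\nu\le e^{2\ell_1+o(m)}(\mu(a)+e^{sm-D})(\nu(b)+e^{-D}).$$
Integrate over the fixed variables. The term $\mu(a)\nu(b)$ gives $I_{i-1}$. The integral of $\mu(a)$ is at most $1$. The integral of $\nu(b)$ is a moment of $\int f(x,\cdot)\,d\mu$ of order at most $m+Q$, and is $e^{O(m\ell_1)}$ by (\ref{T2}). Therefore $I_i\le e^{2\ell_1+o(m)}(I_{i-1}+e^{-D/2})$.

Together with (\ref{low}) and (\ref{up}), this yields $2mv/3\le2Q\ell_1+o(m)+O(1)$. That contradicts the choice of $m$.
\end{proof}

\section{Proof of the main theorem.}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\ell$ be the larger of $\log(2/\delta)$ and a large constant depending on $\eta$. Suppose that $A$ has no corner, and apply Proposition \ref{cont}. We shall show that
\begin{equation}\label{goal}
|B^{(2)}|<e^{6D}.
\end{equation}
Since $c(B)\le D$, the set $B^{(2)}$ has dimension at most $D\ell^{5+5\eta}$ and radius at least $\exp(-2D\ell^{1+2\eta})$. So (\ref{goal}) and (\ref{size}) give $\log|G|<\ell^{10+10\eta}$. If $G$ has exponent $q$, then $B^{(2)}$ contains a subgroup of index at most $q^{\dim B}$, and $\log|G|<\ell^{7+7\eta}\log q$. As $\eta$ is arbitrary, the theorem follows.

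Assume that (\ref{goal}) is false, and put $\eps=10^{-4}$. Let $d(x)=\int f(x,y)\,d\nu$, and let $X_1$ consist of the $x\in X\cap(x_0+B^{(1)})$ with $d(x)\ge1-\eps$. Give each point of $X\cap(x_0+B^{(1)})$ the mass $1/(\delta_X|B^{(1)}|)$. By 3) and Lemma \ref{Y}, the total mass is $1+o(1)$ and the integral of $d$ is at least $1-o(1)$. Averaging (\ref{T1}) over translates of $B^{(3)}$, we see that the integral of $d$ over $X_1$ exceeds the mass of $X_1$ by at most $o(1)$. Hence the complement of $X_1$ has mass $o(1)$, and the integral of $d$ over it is $o(1)$. Define $Z_1$ in the same way from $g$. Then the function
$$H_1(x,z)=H(x,z)1_{X_1}(x)1_{Z_1}(z)1_{Y_0}(x+z)$$
has sum $(1+o(1))|B^{(1)}||B^{(2)}|$.

Take uniform $x_1\in x_0+B^{(1)}+B^{(3)}$ and $y_1\in y_0+B^{(2)}+B^{(4)}$. Let $t\delta_Y$ be the density of $Y_0$ in $y_1+B^{(4)}$. Both $t$ and the left side of the next inequality have expectation $1+o(1)$. So we can fix $x_1,y_1$ with
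\begin{equation}\label{cell}
\E_{x\in x_1+B^{(3)}}\E_{y\in y_1+B^{(4)}}H_1(x,y-x)\ge(1+t)/3 .
\end{equation}

From now on correlations are taken with respect to $B^{(3)}$. Consider its cells $U_1=x_1+B^{(3)}$ and $U_2=y_1-x_1+B^{(3)}+B^{(4)}$. For $x\in X_1$ put $f_x=f(x,\cdot)/d(x)$, so that $\nu(f_x)=1$. Define $g_z$ for $z\in Z_1$ in the same way. On $Y_0^j\times G$ put
$$u_j(\omega,x)=\bX(x)1_{X_1\cap U_1}(x)\prod_{i\le j}(f_x(\omega_i)-1),\qquad
v_j(\omega,z)=\bZ(z)1_{Z_1\cap U_2}(z)\prod_{i\le j}(g_z(\omega_i)-1).$$
Let $k$ and $r$ be the least even integers with $k\ge\ell$ and $r\ge D/k$. Then
$$\Phi_{u_k,v_k}(y)=\frac1{|B^{(3)}|}\sum_{\substack{x\in X_1\cap U_1,\ z\in Z_1\cap U_2\\x+z=y}}\bX(x)\bZ(z)\bigl(\nu(f_xg_z)-1\bigr)^k,$$
and all terms are nonnegative.

Let $(x,z)\in A$. If $f_x(y)g_z(y)\ne0$ for some $y\ne x+z$, then $(x,z)$, $(y-z,z)$, $(x,y-x)$ is a corner. So only $y=x+z$ contributes, and $\nu(f_xg_z)\le2e^{4D}/|Y_0|\le1/2$. Hence (\ref{cell}) and H\"older's inequality across the diagonals give
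$$(1+t)/3\le2^k\alpha^{-1}\delta_Y^{-1/r}t^{1-1/r}\|\Phi_{u_k,v_k}\|_{L^r(y_1+B^{(4)})}.$$
Both $\alpha^{-1}$ and $\delta_Y^{-1/r}$ are at most $e^k$. Therefore
\begin{equation}\label{big}
\|\Phi_{u_k,v_k}\|_{L^r(y_1+B^{(4)})}\ge15^{-k}.
\end{equation}

To get an upper bound, let $F$ be the function of Proposition \ref{grid} with $k'=100k$ in place of $k$. It is bounded by $e^{m_0}$, where $m_0=(2k'+1)D$. We have $P=rm_0\ll D^2$, and so $7k'\lambda^2/\ell^{5+5\eta}\le1/(P\ell^\eta)$. Thus Proposition \ref{grid}, with $Q=Q(1,\eta)$, gives (\ref{hyp}) on $B^{(3)}$ with $M_0=3\eps k'$. By Theorem \ref{moment},
$$\|\Phi_{F1_{U_1}}\|_{B^{(3)},r}\le e^{36\eps k'}.$$
Since $\nu(f_xf_{x'})=1+\nu((f_x-1)(f_{x'}-1))$, the binomial theorem shows that
$$0\le\sum_{j=0}^{k'}\binom{k'}j\Phi_{u_j}\le(1-\eps)^{-2k'}\Phi_{F1_{U_1}}$$
at every point. Each $\Phi_{u_j}$ is positive definite, and $\binom{k'}k\ge100^k$. By Lemma \ref{four},
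$$\|\Phi_{u_k}\|_{B^{(3)},r}\le100^{-k}e^{39\eps k'}\le36^{-k}.$$
The same bound holds for $v_k$. By Lemma \ref{four} and (\ref{avg}), the norm in (\ref{big}) is at most $2\cdot36^{-k}$. This contradiction proves (\ref{goal}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We use Green's symmetrization (see \cite[Lemma 6.2]{Sh}). Let $A\subseteq[1,N]^2$ have density $\delta$ and no corner with $d>0$. By averaging, some set $A\cap(v-A)$ has at least $\delta^2N^2/4$ points. It has no corner with $d$ of either sign. Its image in $(\mathbb Z/2N\mathbb Z)^2$ has no corner either, and has density at least $\delta^2/16$. Theorem \ref{main} gives $\log N\ll_\eps\log^{10+\eps}(2/\delta)$ for every $\eps>0$.
\end{proof}

\begin{note}
The number $10$ is the sum of $7$, from the dimension of $B$, and $3$, from the logarithm of its inverse radius. We do not know whether $L(N)\le\exp(-(\log N)^{1/2-o(1)})$. That would give a bound of the same strength for progressions of length three.
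\end{note}

\end{document}
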